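\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\def\R{\mathbb{R}}
\def\RN{\mathbb{R}^N}
\def\e{\varepsilon}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\jy{\langle y\rangle}
\newcommand{\di}{\mathop{}\!\mathrm{d}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Immediate regularization]{Immediate regularization after blow-up for\\ supercritical semilinear heat equations\\ without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider nonnegative solutions of
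\[
\partial_tu-\Delta u=u^p,\qquad N\ge3,\qquad \frac{N+2}{N-2}<p<\frac{N+1}{N-3}.
\]
For $N=3$ this is the whole supercritical range $p>5$.
A solution may blow up and still have a minimal continuation.
We prove that this continuation loses every singularity immediately.
Near each singular point $(x_0,t_0)$, the solution is comparable to $(|x-x_0|^2+t-t_0)^{-1/(p-1)}$ for $t\ge t_0$, and it is asymptotic to a smooth forward self-similar solution.
No symmetry and no bound on the blow-up rate are assumed.
The conclusion fails for every $p>(N+1)/(N-3)$.
The main step is the uniqueness of the blow-up limit, whose profile may itself be singular.
It follows from a one-sided {\L}ojasiewicz inequality, in which the oscillation of regular steady states around the singular one supplies a term of favorable sign.
\end{abstract}

\maketitle

\section{Introduction and main results}
This paper studies nonnegative solutions of the Cauchy problem
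\begin{equation}\label{P}
\begin{cases}
\partial_tu-\Delta u=u^p, & x\in\RN,\ t>0,\\
u(x,0)=u_0(x), & x\in\RN,
\end{cases}
\end{equation}
where $N\ge3$. Our aim is to show that the minimal solution can never keep a singularity for a positive time, and to describe how the singularity disappears.

We first fix notation. Put
\[
p_S:=\frac{N+2}{N-2},\qquad p_*:=\frac{N+1}{N-3},\qquad m:=\frac2{p-1},\qquad d:=N-2-2m,
\]
with $p_*=\infty$ if $N=3$. Our standing assumption is
\begin{itemize}
\item[(A)] $p_S<p<p_*$\quad (equivalently, $0<d<1$).
\end{itemize}
This range lies below the Joseph--Lundgren exponent $p_{JL}$. The singular stationary solution is
\[
u^*(x):=L|x|^{-m},\qquad L^{p-1}=m(N-2-m).
\]
We write $G_t$ for the heat kernel, $G:=G_1$, $S(t)f:=G_t*f$ and $\jy:=(1+|y|^2)^{1/2}$. For $z_0=(x_0,t_0)$ and $r>0$, set
\[
Q_r(z_0):=B_r(x_0)\times(t_0-r^2,t_0+r^2),\qquad u_{z_0,r}(x,t):=r^mu(x_0+rx,t_0+r^2t).
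\]
The center of a ball or a cylinder is omitted when it is the origin.

\begin{definition}\label{D1}
A measurable function $u\ge0$ is a solution of problem~\eqref{P} on $(0,T)$ if
\[
\infty>u(t)=S(t)u_0+\int_0^tS(t-s)u(s)^p\di s\quad\text{a.e.\ in }\RN\times(0,T).
\]
It is a supersolution if this holds with $\ge$ in place of $=$.
\end{definition}

Let $T_c$ be the supremum of those $T$ for which a supersolution exists. On $(0,T_c)$ there is a solution lying below all supersolutions. It is the \emph{minimal solution}, called the proper solution in \cite{GV97}, and $T_c$ is its complete blow-up time. For bounded $u_0$ it agrees with the classical solution until the latter blows up, and this may happen before $T_c$. Our results are local, and they apply to the following class.

\begin{definition}\label{D2}
Let $\cO\subset\R^{N+1}$ be open. A function $u\in L^{p+1}_{loc}(\cO)$ is a monotone limit solution if it is the pointwise limit of a nondecreasing sequence of nonnegative classical solutions $u_n$ of $\partial_tu-\Delta u=u^p$ in $\cO$. Its singular set $\Sigma(u)$ consists of the points of $\cO$ near which $u$ is unbounded.
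\end{definition}

The set $\Sigma(u)$ is relatively closed, and $u$ is a classical solution outside it.

\begin{proposition}\label{Pmin}
The minimal solution is a monotone limit solution in $\RN\times(0,T_c)$ whenever it belongs to $L^{p+1}_{loc}$ there. This is the case for every bounded $u_0\ge0$.
\end{proposition}

Our first main theorem is as follows.

\begin{theorem}[Immediate regularization (local)]\label{T1}
Suppose {\rm (A)}. Let $u$ be a monotone limit solution, and let $z_0=(x_0,t_0)\in\Sigma(u)$. As $r\to0^+$, the whole family $u_{z_0,r}$ converges in $L^{p+1}_{loc}(\R^{N+1})$ to a function
\[
v(x,t)=\begin{cases}
(-t)^{-m/2}\,W(x/\sqrt{-t}) & \text{if}\ t<0,\\
h(x) & \text{if}\ t=0,\\
t^{-m/2}\,\varphi(x/\sqrt t) & \text{if}\ t>0,
\end{cases}
\]
with the following properties.
\begin{itemize}
\item[(i)] The profile $W$ is positive, and smooth outside a finite set. The function $h$ is positive, smooth in $\RN\setminus\{0\}$ and homogeneous of degree $-m$.
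\item[(ii)] The profile $\varphi$ is positive, smooth and bounded. For $t>0$, $v$ is the minimal solution of problem~\eqref{P} with $u_0=h$.
\item[(iii)] The convergence is locally uniform in $\{t\ge0\}\setminus\{0\}$. In particular, there is $C>0$ such that
\begin{equation}\label{main}
C^{-1}\le\left(|x-x_0|^2+t-t_0\right)^{\frac1{p-1}}u(x,t)\le C
\end{equation}
for all $(x,t)\ne z_0$ near $z_0$ with $t\ge t_0$.
\end{itemize}
Moreover, $\Sigma(u)$ is at most countable.
\end{theorem}

The second main theorem is the global form.

\begin{theorem}[Immediate regularization (global)]\label{T2}
Suppose {\rm (A)}. Let $u_0\ge0$ be bounded with compact support, and let $u$ be the minimal solution. For every $t_0\in(0,T_c)$, the set $\Sigma(u)\cap\{t=t_0\}$ is finite, and there is $\tau>0$ such that
\[
u\in L^\infty_{loc}((t_0,t_0+\tau),L^\infty(\RN)).
\]
If this set is not empty, then $(t-t_0)^{1/(p-1)}\|u(t)\|_{L^\infty(\RN)}$ has a finite positive limit as $t\to t_0^+$.
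\end{theorem}

Both the bound \eqref{main} and the countability of $\Sigma(u)$ fail for every $p>p_*$; see Section~\ref{peak}.

\bigskip
We now review earlier work on singular initial data. For $p_S<p<p_{JL}$, Galaktionov--V\'azquez~\cite{GV97} showed that the minimal solution with $u_0=u^*$ is bounded for $t>0$, so that uniqueness fails. Souplet--Weissler~\cite{SW03} found regular solutions with data slightly above $u^*$. Hisa--Miyamoto~\cite{HM}, whose paper is our starting point, extended the first result to a wide class of nonlinearities by gluing a forward self-similar solution to a radial singular stationary solution. In these works the singularity is prescribed and radial. Theorem~\ref{T1} shows, under (A), that a forward self-similar solution also resolves every singularity that the minimal solution creates before $T_c$.

We turn to earlier work on continuation after blow-up. For subcritical $p$, blow-up is complete (Baras--Cohen~\cite{BC87}). Ni--Sacks--Tavantzis~\cite{NST84} constructed unbounded global weak solutions for $p\ge p_S$, and incomplete blow-up was exhibited in \cite{GV97}. A minimal solution can blow up several times \cite{MV07}, and other continuations can exist \cite{FM07}. Immediate regularization was proved by Fila--Matano--Pol\'a\v cik~\cite{FMP05}; see also Matano--Merle~\cite{MM11}. Their solutions are radial, and the proofs count intersections.

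Without symmetry, Chou--Du--Zheng~\cite{CDZ07} proved that the singular set of the solutions of \cite{NST84} has parabolic dimension at most $N-4/(p-1)$, and that these solutions are classical for large time; see also \cite{So17}. Wang--Wei~\cite{WW} refined the dimension bound for suitable weak solutions. These bounds allow a singularity that stands for an interval of time. To our knowledge, immediate regularization for general nonradial solutions has not been proved before.

\begin{remark}\label{R1}
One difficulty is that type~II blow-up, that is, blow-up faster than $(t_0-t)^{-1/(p-1)}$, has not been excluded under {\rm (A)} outside the radial class treated in \cite{MM04}. It does occur at spatial infinity \cite{QS26}. We do not exclude it either, and we prove the theorems in its possible presence. If $W$ is bounded, then the proof shows that $z_0$ is isolated in $\Sigma(u)$. If $W$ is unbounded, then we do not know whether singular points can accumulate at $z_0$ from the past. The endpoints $p=p_S$ and $p=p_*$, and the general nonlinearities of \cite{HM}, are not treated.
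\end{remark}

We describe the method. The limits of $u_{z_0,r}$ along subsequences are backward self-similar, and their profiles $W$ are critical points of the Giga--Kohn energy $\cE$. We must show that there is only one. Following Simon~\cite{Si83}, one would like to have $|\cE(w)-\cE(W)|\le C\|\cE'(w)\|^{1+\theta}$ for $w$ near $W$. However, $W$ may have singular points modeled on $u^*$. Then $W$ has infinite Morse index, and smooth critical points may accumulate at $W$.

Near each singular point of $W$, a smooth function $w$ that is almost critical has a core. This is a regular stationary solution concentrated at a small scale $\e_i$. Roughly speaking, we prove
\[
\cE(w)-\cE(W)=-\sum_i(c_i+o(1))\e_i^d+O\left(\|\cE'(w)\|^{1+\theta}\right),\qquad c_i>0.
\]
The constants $c_i$ are positive because the regular stationary solutions oscillate around $u^*$ (Lemma~\ref{Lcore}). The oscillating tails of the cores also contribute terms of order $\e_i^d$, but these cancel (Lemma~\ref{Lfin}). The resulting upper bound is enough for convergence. Once $h$ is determined, we identify the limit for $t>0$ by a barrier if the minimal forward self-similar solution is strictly stable, and by a blow-up argument otherwise.

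Related results are known for mean curvature flow. Uniqueness of tangent flows was proved by Chodosh--Schulze~\cite{CS21} for smooth asymptotically conical shrinkers and by Fang--Han~\cite{FH26} for minimal cones with smooth link. Chodosh--Daniels-Holgate--Schulze~\cite{CDS24} showed that the outermost flows leave a conical singularity along the outermost expanders. Section~6 is an analog of the last result.

\medskip
The paper has six sections. Section~2 gives examples and proves Proposition~\ref{Pmin}. Section~3 describes blow-up limits. Section~4 studies the energy near a singular profile. Sections~5 and~6 prove the uniqueness of the limit for $t<0$ and $t>0$, respectively, and Section~6 completes the proofs of the theorems.

\section{Examples}
\subsection{Minimal solutions}
The minimal solution $u$ is the increasing limit of the solutions $u^{(k)}$ with nonlinearity $\min\{u^p,k\}$ and initial data $\min\{u_0,k\}$. We use a concave truncation in the manner of \cite{BC87,BCMR96}. For $\mu\ge1$ and $\e\ge0$, put
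\[
\Pi(s,t):=\left(\mu s^{1-p}+(\mu-1)(p-1)t+\e\right)^{-\frac1{p-1}},\qquad \Pi(0,t):=0.
\]

\begin{lemma}\label{Ltrunc}
The function $\Pi(u,t)$ is a supersolution on $(0,T_c)$ with initial data $\Pi(u_0,0)$.
\end{lemma}
\begin{proof}
We have $\Pi_s=\mu(\Pi/s)^p$ and $\Pi_t=-(\mu-1)\Pi^p$. Since $\Pi/s$ is nonincreasing in $s$, $\Pi$ is concave in $s$. Hence
\[
(\partial_t-\Delta)\Pi(u^{(k)},t)\ge\Pi(u^{(k)},t)^p\left(\mu\min\{1,k(u^{(k)})^{-p}\}-\mu+1\right).
\]
If $\e>0$, the right-hand side is bounded and tends to $\Pi(u,t)^p$ a.e. We may therefore let $k\to\infty$ in the integral form of this inequality. The case $\e=0$ follows by monotone convergence.
\end{proof}

\begin{proof}[Proof of Proposition~{\rm\ref{Pmin}}]
Take $\mu=1$ and $\e=1/n$. By Lemma~\ref{Ltrunc}, the minimal solution $u_n$ with initial data $\Pi(u_0,0)$ is at most $n^{1/(p-1)}$ on $(0,T_c)$. Thus it is classical. The sequence $u_n$ increases to a solution of problem~\eqref{P} lying below $u$, which must be $u$.

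Let $u_0$ be bounded. For small $t_1>0$, the functions $u_n(t_1)$ and $\nabla u_n(t_1)$ are uniformly bounded. The weighted energy estimates of Giga--Kohn~\cite{GK87}, centered at $(0,T)$ with $T<T_c$, then bound $u_n$ in $L^{p+1}_{loc}(\RN\times(t_1,T))$. These estimates are the case $\psi\equiv1$ of the proof of Lemma~\ref{Lmono} below.
\end{proof}

\subsection{Borderline solutions}
Consider the Dirichlet problem in a bounded smooth domain $\Omega$ with initial data $\lambda u_0$, where $0\le u_0\in L^\infty(\Omega)$ and $u_0\not\equiv0$. Let $\lambda^*$ be the supremum of those $\lambda$ for which the classical solution is global. The limit as $\lambda\uparrow\lambda^*$ is the borderline solution of \cite{NST84}. The energy identity bounds the approximations in $L^{p+1}_{loc}$; see \cite{CDZ07}. Hence Theorem~\ref{T1} applies in $\Omega\times(0,\infty)$.

\subsection{Peaking solutions}\label{peak}
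For $p_S<p<p_{JL}$ there is a global radial solution with bounded data whose only singular point is $(0,1)$; see \cite{GV97} and \cite[Appendix~Ga]{QS19}. The minimal solution agrees with it for $t<1$ and has $T_c=\infty$. Thus singular points occur for every $p$ satisfying (A).

Now let $p>p_*$, and let $k\le N-1$ be the least dimension in which $p$ is supercritical. Then $p$ is below the Joseph--Lundgren exponent of dimension $k$. Regarding the above solution on $\R^k$ as a function on $\RN$, we obtain a minimal solution that is singular on $\{0\}\times\R^{N-k}\times\{1\}$. Hence Theorem~\ref{T1} fails.

\section{Blow-up limits}
From now on we assume (A). We let $u=\lim u_n$ be a monotone limit solution with $0\in\Sigma(u)$, and we fix $R>0$ with $\overline{Q_{4R}}\subset\cO$. Constants do not depend on $n$. Lemmas~\ref{Lmono}--\ref{Ldef} are essentially contained in \cite{GK87,CDZ07} and \cite[Part~1]{WW}. We include proofs in the form that we need.

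A classical solution $v$ satisfies
\begin{equation}\label{id}
|\nabla v|^2=v^{p+1}+\tfrac12(\Delta-\partial_t)v^2,\qquad
v_t^2=\operatorname{div}(v_t\nabla v)-\partial_t\left(\frac{|\nabla v|^2}2-\frac{v^{p+1}}{p+1}\right).
\end{equation}
Testing with cutoff functions, we see that a bound for $v$ in $L^{p+1}(Q_2)$ gives bounds for $\nabla v$ and $v_t$ in $L^2(Q_1)$.

Let $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ be the inner product and the norm of $L^2(G\di y)$, and let $H^1_G$ be the corresponding Sobolev space. Put
\[
A:=-\Delta+\frac y2\cdot\nabla+\frac m2,\qquad \cM(w):=Aw-w^p,
\]
\[
\cE(w):=\int_{\RN}\left(\frac{|\nabla w|^2}2+\frac m4w^2-\frac{w^{p+1}}{p+1}\right)G\di y.
\]
For $z=(x_0,t_0)\in Q_R$, the function $w(y,s):=e^{-ms/2}u_n(x_0+e^{-s/2}y,t_0-e^{-s})$ solves $w_s=-\cM(w)$. Fix $\psi\in C_c^\infty(B_{3R})$ with $0\le\psi\le1$ and $\psi=1$ on $B_{2R}$. Let $\Psi(y,s):=\psi(x_0+e^{-s/2}y)$, and define $E(s)$ as $\cE(w(s))$ with $G$ replaced by $\Psi^2G$. Put $s_0:=-2\log R$.

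\begin{lemma}\label{Lmono}
For $z\in Q_R$ and $s_0\le s_1<s_2$,
\begin{equation}\label{mono}
E(s_2)+\frac12\int_{s_1}^{s_2}\|\Psi w_s\|^2\di s\le E(s_1)+Ce^{-s_1}.
\end{equation}
For $z\in Q_{R/2}$ and small $r>0$,
\begin{equation}\label{morrey}
\iint_{Q_r(z)}\left(u_n^{p+1}+|\nabla u_n|^2+r^2|\partial_tu_n|^2\right)\le Cr^{d+2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $I:=\frac12\int w^2\Psi^2G$ and $P:=\int w^{p+1}\Psi^2G$. Multiplying the equation by $w_s\Psi^2G$ and by $w\Psi^2G$, we get
\[
E'\le-\tfrac12\|\Psi w_s\|^2+\omega,\qquad I'\ge-2E+\tfrac{p-1}{p+1}P-\omega.
\]
Here $\omega$ bounds the terms containing derivatives of $\Psi$. They are supported in $\{|y|\ge Re^{s/2}\}$, so we can take
\[
\omega(s):=C\exp(-ce^s)\int_{B_{3R}}\left(1+u_n^{p+1}+|\nabla u_n|^2\right)(x,t_0-e^{-s})\di x.
\]
Since $u_n\le u\in L^{p+1}_{loc}$, \eqref{id} gives $\int_s^\infty\omega\le Ce^{-s}$. This proves \eqref{mono}.

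We also have $\int_{s_0}^{s_0+1}E\le C$, so $E\le C$ for $s\ge s_0+1$. By H\"older's inequality, $\tilde I:=I-\int_s^\infty\omega$ satisfies $\tilde I'\ge c\tilde I_+^{(p+1)/2}-C$. Since $\tilde I$ does not blow up, $I\le C$. Consequently $\int_s^{s+2}P\le C$. Applying this at the center $(x_0,t_0+2r^2)$, we bound the first term in \eqref{morrey}. The other terms are bounded by \eqref{id} and scaling.
\end{proof}

Fix $0\le\chi\in C_c^\infty(0,1)$ with $\int\chi=1$, and set
\[
\Theta_{u_n}(z,r):=\int\chi(s+2\log r)E(s)\di s.
\]
By \eqref{mono}, $\Theta_{u_n}(z,r_1)\le\Theta_{u_n}(z,r_2)+Cr_2^2$ for $r_1<r_2$. By \eqref{id}, $\Theta_{u_n}$ is an integral of $u_n^{p+1}$ and $u_n^2$ against smooth kernels with Gaussian decay. Therefore the limits
\[
\Theta_u(z,r):=\lim_{n\to\infty}\Theta_{u_n}(z,r),\qquad \Theta_0=\Theta_u(0):=\lim_{r\to0^+}\Theta_u(0,r)
\]
exist. They are finite by \eqref{morrey}. For a rescaling of $u_n$, we define $\Theta$ by rescaling $\Theta_{u_n}$.

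Consider $v_j=(u_{n_j})_{z_j,r_j}$ with $z_j\to0$ and $r_j\to0$. By \eqref{morrey}, along a subsequence, $v_j\to v$ weakly in $H^1_{loc}(\R^{N+1})$ and strongly in $L^q_{loc}$ for $q<p+1$. Moreover $v_j^{p+1}\rightharpoonup v^{p+1}+\mu$ for a measure $\mu\ge0$. We call $(v,\mu)$, or simply $v$, a \emph{limit flow}. It is a weak solution in $\R^{N+1}$. For all $z$ and $r$ it satisfies \eqref{morrey} and $\mu(Q_r(z))\le Cr^{d+2}$.

Since \eqref{morrey} controls the Gaussian tails, $\Theta_{v_j}$ converges locally uniformly to a bounded function $\Theta_v(z,r)$ determined by $(v,\mu)$. This function is nondecreasing in $r$, and we write $\Theta_v(z):=\Theta_v(z,0^+)$. If $\Theta_v(0,\cdot)$ is constant, then \eqref{mono} shows that $v$ is \emph{self-similar}:
\begin{equation}\label{ss}
mv+x\cdot\nabla v+2t\,\partial_tv=0\quad\text{for}\ t<0.
\end{equation}

By a diagonal argument, the class of limit flows is compact, and it is invariant under translations and scalings. In particular it contains the subsequential limits of $v_{z,r}$ and of $u_{0,r}$ as $r\to0^+$, which we call \emph{tangent flows} of $v$ at $z$ and of $u$, respectively. It also contains the \emph{blow-downs} of $v$, obtained as $r\to\infty$. All of these satisfy \eqref{ss}.

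\begin{lemma}\label{Lreg}
Let $v_j$ define a limit flow $v$, and let $z\in\R^{N+1}$. Alternatively, let $v_j=u_j$, $v=u$ and $z=0$. If $\Theta_v(z)\le0$, then $v_j$ is uniformly bounded near $z$. In particular, $\Theta_0>0$.
\end{lemma}
\begin{proof}
Suppose not. The doubling lemma \cite[Lemma~5.1]{PQS07} gives, along a subsequence, points $z_j'\to z$ such that $\lambda_j:=v_j(z_j')^{-1/m}\to0$ and $(v_j)_{z_j',\lambda_j}\le2^m$ on cylinders exhausting $\R^{N+1}$. These functions converge locally uniformly to a bounded limit flow $\tilde v$ with $\tilde v(0)=1$. By monotonicity,
\[
0=\Theta_{\tilde v}(0)\le\Theta_{\tilde v}(0,r)\le\Theta_v(z)\le0\quad\text{for all}\ r>0.
\]
Thus $\tilde v$ is bounded and self-similar. It therefore vanishes for $t<0$, which contradicts $\tilde v(0)=1$.
\end{proof}

\begin{lemma}\label{Ldef}
Every limit flow has $\mu=0$.
\end{lemma}
\begin{proof}
Suppose that $\mu\ne0$, and let $\mathcal D$ be a weak limit of the measures $|\partial_tv_j|^2$. By the usual covering argument,
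\[
r^{-d-2}\iint_{Q_r(z)}v^{p+1}+r^{-d}\mathcal D(Q_r(z))\to0\quad\text{as}\ r\to0^+
\]
outside a set of zero $(d+2)$-dimensional parabolic Hausdorff measure. Such a set is $\mu$-null, so the convergence holds at some $z\in\operatorname{supp}\mu$. By Lemma~\ref{Lreg}, $\Theta_v(z)>0$.

A tangent flow at $z$ thus has the form $(0,\mu')$ with $\mu'\ne0$, and it is defined by a sequence whose time derivatives tend to $0$ in $L^2_{loc}$. By \eqref{id}, the energy densities of this sequence converge to $(\frac12-\frac1{p+1})\mu'$, and $\mu'=\mu_0\otimes\mathrm dt$ for a measure $\mu_0$ on $\RN$. Since $\chi$ was arbitrary, the bounded function
\[
\tau\mapsto\tau^{-d/2}\int e^{-|x-x'|^2/4\tau}\di\mu_0(x')
\]
is nondecreasing for each $x$. By Lemma~\ref{Lreg}, its limit as $\tau\to0^+$ is positive if $x\in\operatorname{supp}\mu_0$. By Karamata's Tauberian theorem, $r^{-d}\mu_0(B_r(x))$ has a finite positive limit at each such $x$. Marstrand's theorem \cite[Theorem~14.10]{Ma95} states that this can happen on a set of positive $\mu_0$-measure only if $d$ is an integer. This contradicts (A).
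\end{proof}

Hence $\Theta_v$ is given by the original formula with $\Psi=1$, and $v$ is bounded near $z$ if and only if $\Theta_v(z)=0$. Together with a diagonal argument, Lemmas~\ref{Lreg} and~\ref{Ldef} give the following property.
\begin{itemize}
\item[(R)] If limit flows, or rescalings of $u$ or $u_n$ as above, converge to $v$, then they converge in $L^{p+1}_{loc}$. They also converge in $C^1$ near every point near which $v$ is bounded.
\end{itemize}

We use two classification results.

\begin{proposition}\label{Pclass}
Suppose {\rm (A)}.
\begin{itemize}
\item[(i)] {\rm(\cite[Theorem~6.1]{BV91})} The only positive smooth solution of $-\Delta g+L^{p-1}g=g^p$ on $\mathbb S^{N-1}$ is $g=L$.
\item[(ii)] {\rm(\cite{Zo95})} A positive classical solution of $-\Delta U=U^p$ in $\RN$ with $U\le C|x|^{-m}$ is radial about some point.
\end{itemize}
\end{proposition}
The hypotheses of \cite{BV91} hold because $p<p_*$ and $(p-1)L^{p-1}=N-2+d<N-1$.

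\begin{lemma}\label{Lprof}
Let $v$ be a self-similar limit flow with profile $W:=v(\cdot,-1)\not\equiv0$.
\begin{itemize}
\item[(i)] The function $v$ is bounded and positive near $(x,0)$ for every $x\ne0$.
\item[(ii)] If $v$ is independent of $t$, then $v=u^*$.
\item[(iii)] The profile $W$ is smooth outside a finite, possibly empty, set $\{y_1,\dots,y_J\}$. Every tangent flow of $v$ at $(y_i,-1)$ is $u^*$. With $\rho(y):=\min\{1,|y-y_1|,\dots,|y-y_J|\}$, we have
\begin{equation}\label{Wbd}
C^{-1}\le\rho^m\jy^mW\le C,
\end{equation}
and $W=(L+o(1))\rho^{-m}$, $|\nabla W|\le C\rho^{-m-1}$ as $y\to y_i$.
\end{itemize}
\end{lemma}
\begin{proof}
(i) Let $\tilde v$ be a tangent flow at $(x,0)$. Rescaling \eqref{ss}, we see that $\tilde v$ is invariant in the direction $x$ for $t<0$. For large $r$, $Q_r$ contains at least $cr$ disjoint translates, in that direction, of any given cylinder in $\{t<0\}$. Since $\iint_{Q_r}\tilde v_t^2\le Cr^d$ and $d<1$, we get $\tilde v_t=0$ for $t<0$. Now $cr^3$ translates are available, and $\iint_{Q_r}\tilde v^{p+1}\le Cr^{d+2}$ gives $\tilde v=0$ for $t<0$. Hence $\Theta_v((x,0))=0$, and $v$ is bounded near $(x,0)$. Positivity follows from the strong maximum principle for nonnegative supersolutions of the heat equation.

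(ii) The function $v$ is homogeneous of degree $-m$, and it is smooth for $x\ne0$ by (i). Proposition~\ref{Pclass}(i) applies.

(iii) Rescaling \eqref{ss} shows that every tangent flow at $(y,-1)$ is independent of $t$. At a singular point it is nontrivial, so it equals $u^*$. By (R), the singular points of $W$ are isolated and $W$ has the stated behavior near them. By (i) and self-similarity, $W$ is comparable to $|y|^{-m}$ for large $|y|$. The assertion follows.
\end{proof}

Every tangent flow of $u$ satisfies the hypothesis of Lemma~\ref{Lprof}, with $\cE(W)=\Theta_0$. By (i), (R) and compactness, we may decrease $R$ and find $C_1$ such that
\begin{equation}\label{outer}
u(x,t)\le C_1|x|^{-m}\quad\text{if}\ 0<|x|<4R\ \text{and}\ C_1|t|\le|x|^2.
\end{equation}

\section{Singular profiles}
\subsection{The energy of a core}
Let $U$ be the radial solution of $-\Delta U=U^p$ with $U(0)=1$. It is positive and decreasing, and $|x|^mU\to L$ at infinity \cite[Section~9]{QS19}. Put $U_\alpha:=\alpha^{-m}U(\cdot/\alpha)$ for $\alpha>0$, and $U_0:=u^*$. Define
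\[
\cC(a,b):=\frac12(a^p+b^p)(a-b)-\frac{a^{p+1}-b^{p+1}}{p+1}.
\]
This is the error of the trapezoidal rule. Hence $|\cC(a,b)|\le Cb^{p-2}|a-b|^3$ as long as $a/b\ge0$ stays bounded.

\begin{lemma}\label{Lcore}
There is $c_*>0$ such that $\int_{\RN}\cC(U_\alpha,u^*)\di x=-c_*\alpha^d$ for all $\alpha\ge0$.
\end{lemma}
\begin{proof}
By scaling it suffices to treat $\alpha=1$. Write $U=|x|^{-m}(L+\omega(t))$ with $t=\log|x|$. Then
\[
\omega''+d\omega'+f(\omega)=0,\qquad f(\omega):=(L+\omega)^p-L^{p-1}(L+\omega).
\]
Since $\varkappa^2:=f'(0)-d^2/4=N-2+d-d^2/4>0$, the origin is a stable focus. Thus
\[
\omega(t)=e^{-dt/2}\left(a_0\cos(\varkappa t+t_1)+o(1)\right)\quad\text{as}\ t\to\infty
\]
with $a_0\ne0$, and the expansion may be differentiated twice. The equation gives
\[
\left(e^{dt}(\omega\omega''-\omega'^2)\right)'=e^{dt}\left(f(\omega)-\omega f'(\omega)\right)\omega'=-2e^{dt}\left(\cC(L+\omega,L)\right)'.
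\]
Integrating over $\R$, and by parts on the right, we obtain
\[
-a_0^2\varkappa^2=2d\int_\R e^{dt}\,\cC(L+\omega,L)\di t=\frac{2d}{|\mathbb S^{N-1}|}\int_{\RN}\cC(U,u^*)\di x.\qedhere
\]
\end{proof}

\subsection{The linearized operator}
Let $W$ be as in Lemma~\ref{Lprof}, and put $\cA:=A-pW^{p-1}$. Choose $\delta>0$ so that the balls $B_{4\delta}(y_i)$ are disjoint, and let $\Omega$ be the union of the annuli $\{\delta/2<|y-y_i|<3\delta\}$. Define Banach spaces of functions on $\RN\setminus\{y_1,\dots,y_J\}$ by the norms
\[
\|f\|_{Y_\nu}:=\|f\|_{L^{2N}(\Omega)}+\left\|\frac{\rho^{2-\nu}\jy f}{W}\right\|_{L^\infty(\RN\setminus\Omega)},\qquad
\|\zeta\|_{X_\nu}:=\left\|\frac{\rho^{-\nu}\zeta}{W}\right\|_{L^\infty}+\|A\zeta\|_{Y_\nu}.
\]
The spaces shrink as $\nu$ increases. By interior estimates, $\|\zeta\|_{X_\nu}$ controls $\rho^{m+1-\nu}|\nabla\zeta|$ on bounded sets, and it controls $\zeta$ in $W^{2,2N}_{loc}$ away from the $y_i$.

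Suppose that $\nu+\nu'>-d$. Since $2m+2=N-d$, the pairing $\langle\cdot,\cdot\rangle$ is bounded on $Y_\nu\times X_{\nu'}$. Green's formula holds on $X_\nu\times X_{\nu'}$, because the boundary terms on $\partial B_r(y_i)$ are $O(r^{\nu+\nu'+d})$. In particular, $X_\nu\subset H^1_G$ for $\nu>-d/2$.

Fix $\nu_0\in(0,1-d)$.

\begin{lemma}\label{Llin}
There are a finite-dimensional space $\cK\subset Y_{\nu_0}$ and maps $\ell$, $\ell'$, consisting of $K$ and $K'$ point evaluations, respectively, such that the following maps are isomorphisms:
\begin{align*}
X_\nu\times\cK&\to Y_\nu\times\R^K, & (\zeta,g)&\mapsto(\cA\zeta+g,\ell\zeta), &&\text{for}\ -d/2<\nu\le\nu_0,\\
X_\nu\times\cK&\to Y_\nu\times\R^{K+K'}, & (\zeta,g)&\mapsto(\cA\zeta+g,\ell\zeta,\ell'\zeta), &&\text{for}\ -1<\nu<-d/2.
\end{align*}
\end{lemma}
\begin{proof}
We follow the standard scheme for conical singularities \cite{LM85}. The model operator at $y_i$ is $\cA_0:=-\Delta-pL^{p-1}|y|^{-2}$. It annihilates the product of $|y|^{\nu-m}$ and a spherical harmonic of degree $l$ exactly when
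\[
\nu^2+d\nu+N-2+d=l(l+N-2).
\]
The roots are $-d/2\pm i\varkappa$ for $l=0$, and $-1$ and $1-d$ for $l=1$. For $l\ge2$ they are real and lie outside $[-1,1-d]$.

Let $\nu$ belong to $I_-:=(-1,-d/2)$ or to $I_+:=(-d/2,1-d)$. In the variables $(\log|y|,y/|y|)$, and after conjugation by the weight, $\cA_0$ is a translation invariant elliptic operator on $\R\times\mathbb S^{N-1}$ with no purely imaginary indicial root. Its Green function decays exponentially. Hence $\cA_0$ has a bounded two-sided inverse from $|y|^{\nu-m-2}L^\infty$ to $|y|^{\nu-m}L^\infty$, given by the same kernel for all $\nu$ in the same interval.

By Lemma~\ref{Lprof}(iii), $\cA$ is a small perturbation of the model in a small ball about $y_i$. Cutting off the perturbation and using a Neumann series, we obtain a local inverse of $\cA$ with the same properties, for $\nu$ in any given compact subset of $I_-\cup I_+$. This has two consequences for $\nu\in I_-\cup I_+$.
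\begin{itemize}
\item[(a)] For $f\in Y_\nu$ there is $\zeta\in X_\nu$ such that $f-\cA\zeta$ vanishes near every $y_i$.
\item[(b)] If $\zeta\in X_\nu$ and $\cA\zeta\in Y_{\nu'}$, with $\nu'$ in the same interval as $\nu$, then $\zeta\in X_{\nu'}$.
\end{itemize}

Next, if $|f|\le\jy^{-m-1}$, then Mehler's formula gives
\[
|A^{-1}f(y)|\le C\int_0^\infty e^{-ms/2}\langle e^{-s/2}y\rangle^{-m-1}\di s\le C\jy^{-m}.
\]
Since $W^{p-1}=O(|y|^{-2})$, a Neumann series provides a local inverse of $\cA$ near infinity as well. We patch these inverses with a Dirichlet inverse of $A$ on the remaining bounded region, using a partition of unity. The errors factor through operators of order at most one, supported in a compact set away from the $y_i$. They are therefore compact, and $\cA:X_\nu\to Y_\nu$ is Fredholm.

Let $\cK$ be a complement of $\cA X_{\nu_0}$ in $Y_{\nu_0}$, and choose $\ell$ to be an isomorphism on the kernel of $\cA$ in $X_{\nu_0}$. Then $(\zeta,g)\mapsto(\cA\zeta+g,\ell\zeta)$ is an isomorphism for $\nu=\nu_0$. By (a), it is surjective for every $\nu\le\nu_0$ in $I_-\cup I_+$. By (b), its kernel is trivial for $-d/2<\nu\le\nu_0$, and it is one and the same finite-dimensional space for all $\nu\in I_-$. Choose $\ell'$ to be an isomorphism on that space.
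\end{proof}

\subsection{A finite-dimensional inequality}
We allow the singular points to move. Take $\chi_i\in C_c^\infty(B_{2\delta}(y_i))$ with $\chi_i=1$ on $B_\delta(y_i)$. For small $b=(b_1,\dots,b_J)\in(\RN)^J$, set
\[
\Xi_b(y):=y+\sum_i\chi_i(y)b_i,\qquad \kappa_b:=\frac{G\circ\Xi_b}{G}\det D\Xi_b,\qquad \cE_b(w):=\cE(w\circ\Xi_b^{-1}).
\]
The gradient of $\cE_b$ is $\cM_b(w):=\kappa_b\,\cM(w\circ\Xi_b^{-1})\circ\Xi_b$. After the change of variables, the coefficients of $\cE_b$ and $\cM_b$ are smooth in $y$ and analytic in $b$. They depend on $b$ only in $\bigcup_iB_{2\delta}(y_i)$. In $B_\delta(y_i)$,
\[
\cM_b(W+\zeta)=\kappa_b\left(A\zeta+\tfrac12b_i\cdot\nabla(W+\zeta)-(W+\zeta)^p+W^p\right).
\]
Expanding in powers of $\zeta/W$, we see that $\cE_b(W+\zeta)\in\R$ and $\cM_b(W+\zeta)\in Y_{\nu_0}$ are analytic functions of small $b$ and small $\zeta\in X_{\nu_0}$.

By Lemma~\ref{Llin} and the implicit function theorem, for small $\xi=(a,b)\in\R^K\times(\RN)^J$ there is $W_\xi\in W+X_{\nu_0}$, analytic in $\xi$, such that
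\[
W_0=W,\qquad g_\xi:=\cM_b(W_\xi)\in\cK,\qquad \ell(W_\xi-W)=a.
\]
Let $\cA_\xi$ be the linearization of $\cM_b$ at $W_\xi$. For each $\nu$, it is analytic in $\xi$ as an operator from $X_\nu$ to $Y_\nu$. Hence, for each fixed $\nu$, Lemma~\ref{Llin} holds uniformly for $\cA_\xi$ when $\xi$ is small.

For $\eta\in\R^{K'}$ and $\nu\in(-d,-d/2)$, define $Z=Z(\xi,\eta)\in X_\nu$ by
\[
\cA_\xi Z\in\cK,\qquad \ell Z=0,\qquad \ell'Z=\eta.
\]
It is analytic in $\xi$ and linear in $\eta$. Its germ at $\xi=0$ does not depend on $\nu$, because the spaces are nested. This function will represent the tails of the cores. Finally, define analytic functions of $(\xi,\eta)$ by
\begin{gather*}
\Gamma_1:=g_\xi+\cA_\xi Z\in\cK,\qquad \Gamma_2:=(\partial_b\cE_b)(W_\xi)+\langle(\partial_b\cM_b)(W_\xi),Z\rangle,\\
H:=\cE_b(W_\xi)-\cE(W)+\tfrac12\langle g_\xi,Z\rangle.
\end{gather*}
The point of the next lemma is that $\eta$ enters through its square.

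\begin{lemma}\label{Lfin}
There are $C,\theta_0>0$ such that, near $(\xi,\eta)=0$,
\[
|H|\le C\left(|\Gamma_1|+|\Gamma_2|+|\eta|^2\right)^{1+\theta_0}.
\]
\end{lemma}
\begin{proof}
Put $\cN:=(|\Gamma_1|^2+|\Gamma_2|^2+|\eta|^4)^{1/2}$, with a Euclidean norm on $\cK$, and work in a small closed ball. If $\cN=0$, then $Z=0$ and $\xi$ is a critical point of the analytic function $\xi\mapsto\cE_b(W_\xi)$. Near $0$ this function has only the critical value $\cE(W)$. Thus $H=0$ on $\{\cN=0\}$, and we may assume that $\cN\not\equiv0$.

Consider the points with $\cN>0$ at which $|H|$ attains its maximum over the level set of $\cN$. They form a subanalytic set whose closure meets $\{\cN=0\}$. By the curve selection lemma (see \cite{BM88}), there is an analytic arc $(\xi(\tau),\eta(\tau))$ that lies in this set for small $\tau>0$ and in $\{\cN=0\}$ for $\tau=0$. Along it, $\cN=(c+o(1))\tau^q$ for some $c>0$ and an integer $q\ge1$. Hence $\Gamma_1,\Gamma_2=O(\tau^q)$, and $\eta=O(\tau^j)$ with $j=\lceil q/2\rceil$.

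Let a dot denote $\mathrm d/\mathrm d\tau$. We have $\dot g_\xi=\cA_\xi\dot W_\xi+\dot b\cdot(\partial_b\cM_b)(W_\xi)$. Green's formula for $\dot W_\xi\in X_{\nu_0}$ and $Z$ gives
\[
\frac{\mathrm d}{\mathrm d\tau}\cE_b(W_\xi)=\dot b\cdot(\partial_b\cE_b)(W_\xi)+\langle g_\xi,\dot W_\xi\rangle
=\dot b\cdot\Gamma_2+\langle\Gamma_1,\dot W_\xi\rangle-\langle\dot g_\xi,Z\rangle.
\]
Therefore
\[
\dot H=O(\tau^q)+\tfrac12\left(\langle g_\xi,\dot Z\rangle-\langle\dot g_\xi,Z\rangle\right).
\]
Substitute $g_\xi=\Gamma_1-\cA_\xi Z$. The terms containing $\Gamma_1$ are $O(\tau^q)$. Moreover, $Z=\tau^jZ_0+O(\tau^{j+1})$ and $\cA_\xi Z=\tau^jf_0+O(\tau^{j+1})$ for some $Z_0$ and $f_0$. In the remaining terms the coefficients of $\tau^{2j-1}$ cancel, which leaves $O(\tau^{2j})=O(\tau^q)$.

Hence $|H|\le C\tau^{q+1}\le C\cN^{1+1/q}$ on the arc. The arc meets every small positive level of $\cN$ at a maximum point of $|H|$. The lemma follows with $\theta_0=1/q$.
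\end{proof}

\section{Uniqueness of the limit (backward)}
In this section $w$, $\Psi$ and $E$ refer to $u_n$ and the center $z=0$. For large integers $k$, put
\[
\beta_k:=\Theta_u(0,e^{-k/2})-\Theta_0+C_0e^{-k},\qquad D_k:=(\beta_{k-2}-\beta_{k+2})^{1/2}.
\]
If $C_0$ is large, then \eqref{mono} shows that $\beta_k$ decreases to $0$. It also shows that, for all $n\ge n(k)$,
\begin{gather}
\frac12\int_{k-1}^{k+2}\|\Psi w_s\|^2\di s+e^{-k}\le D_k^2,\label{Dk}\\
\beta_{k+2}\le E(s)-\Theta_0+CD_k^2\quad\text{for}\ k\le s\le k+1.\label{bk}
\end{gather}
The following one-sided {\L}ojasiewicz inequality is the center of the paper.

\begin{proposition}\label{Ploj}
There is $\theta\in(0,1)$ such that $\beta_{k+2}\le D_k^{1+\theta}$ for all large $k$.
\end{proposition}
\begin{proof}
Otherwise there are $k_j\to\infty$ with $\beta_{k_j+2}>D_{k_j}^{1+1/j}$. We pass to subsequences freely and mostly omit the index $j$. In particular, $k=k_j$ and $D=D_{k_j}\to0$. It suffices to show that $\beta_{k+2}\le CD^{1+\theta}$ with $C$ and $\theta>0$ independent of $j$.

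\medskip
\noindent\emph{Step 1. Choice of a time.}
Take $n=n_j\ge n(k)$ so large that $(u-u_n)_{0,e^{-k/2}}\to0$ in $L^{p+1}_{loc}$. By \eqref{Dk} and the Hardy--Littlewood maximal inequality, there is $s_j\in[k,k+1]$ such that
\begin{equation}\label{max}
\int_{|s-s_j|<\tau}\|\Psi w_s\|^2\di s\le C\tau D^2\quad\text{for all}\ 0<\tau\le1.
\end{equation}
The functions $v_j:=(u_n)_{0,e^{-s_j/2}}$ converge to a tangent flow $v$ of $u$. Let $W$ be its profile, so that $\cE(W)=\Theta_0$. We use the objects of Section~4 for this $W$.

Put $w_j:=(\Psi w)(\cdot,s_j)$. On bounded sets it equals $v_j(\cdot,-1)$ for large $j$. By \eqref{outer}, $u_n$ and $\nabla u_n$ are uniformly bounded for $2R\le|x|\le3R$ and small $|t|$. The errors caused by $\Psi$ are therefore $O(e^{-k})$. Thus \eqref{Dk}--\eqref{max} give
\begin{equation}\label{slice}
\|\cM(w_j)\|\le CD,\qquad \beta_{k+2}\le\cE(w_j)-\cE(W)+CD^2.
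\end{equation}

\medskip
\noindent\emph{Step 2. The cores.}
In terms of $v_j$,
\[
w_s=-\tfrac12(-t)^{m/2}\left(mv_j+x\cdot\nabla v_j+2t\,\partial_tv_j\right).
\]
For bounded $x$ and small $r$, \eqref{max} and \eqref{morrey} thus imply
\[
r^{-d}\iint_{Q_r((x,-1))}|\partial_tv_j|^2\le C(r^{2-d}D^2+r^2).
\]
Consequently, every limit of $(v_j)_{(x_j,-1),\lambda_j}$, with $x_j$ bounded and $\lambda_j\to0$, is independent of $t$.

Let $y_i+b_i$ be a maximum point of $w_j$ in $\overline{B_\delta(y_i)}$. Write the maximum as $\e_i^{-m}$, and put $z_i:=(y_i+b_i,-1)$. By (R), $w_j\to W$ locally uniformly away from the $y_i$. Hence $\e_i\to0$ and $b_i\to0$. We claim that
\begin{equation}\label{cores}
(v_j)_{z_i,\lambda_j}\to U_\alpha\quad\text{whenever}\quad \lambda_j\to0\ \ \text{and}\ \ \e_i/\lambda_j\to\alpha\in[0,\infty).
\end{equation}

For $\alpha>0$ it suffices to take $\lambda_j=\e_i$. The traces at $t=0$ converge in $L^2_{loc}$, so any limit $\tilde U(x)$ satisfies $\tilde U\le1$. By (R), $\tilde U(0)=1$. Since $\tilde U$ is not self-similar, $\Theta_{\tilde U}(0,\infty)>0$. By Lemma~\ref{Lprof}(ii), every blow-down of $\tilde U$ is $u^*$. Then (R) gives $\tilde U\le C|x|^{-m}$, and Proposition~\ref{Pclass}(ii) gives $\tilde U=U$.

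Let $\alpha=0$, and let $\tilde v$ be a limit. By monotonicity,
\[
\Theta_U(0,\infty)\le\Theta_{\tilde v}(0,r)\le\Theta_v((y_i,-1))\quad\text{for all}\ r>0.
\]
Both ends equal $\cE(u^*)>0$. Hence $\tilde v$ is self-similar, and $\tilde v=u^*$ by Lemma~\ref{Lprof}(ii). This proves \eqref{cores}.

Let $\rho_b(y):=\min\{1,\min_i|y-y_i-b_i|\}$. By \eqref{cores}, (R) and compactness, for $y$ in any fixed bounded set we have $v_j\le C\rho_b(y)^{-m}$ in $Q_{c\rho_b(y)}((y,-1))$. In this cylinder, $w_s$ solves a linear parabolic equation with bounded drift and with potential $O(\rho_b(y)^{-2})$. Interior estimates and \eqref{max} therefore give, on bounded sets,
\begin{equation}\label{point}
w_j+\rho_b|\nabla w_j|\le C\rho_b^{-m},\qquad |\cM(w_j)|\le CD\rho_b^{-N/2}\le CD\rho_b^{-m-2}.
\end{equation}

\medskip
\noindent\emph{Step 3. Modification near infinity.}
Let $\bar w:=2C_1(|y|^{-m}-|y|^{-m-1})$, so that $A\bar w=C_1|y|^{-m-1}+O(|y|^{-m-2})$. By \eqref{outer}, we can fix $R_1$ so large that $B_{R_1}$ contains all $B_{4\delta}(y_i)$ and
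\[
w_j\le\bar w,\qquad \cM(\bar w)\ge0,\qquad p\bar w^{p-1}\le m/4\qquad\text{for}\ |y|\ge R_1.
\]
There is a solution $\tilde w$ of $\cM(\tilde w)=0$ in $\{|y|>R_1\}$, between $0$ and $\bar w$, that equals $w_j$ on $\partial B_{R_1}$. Testing the difference of the equations with $w_j-\tilde w$, we see that this function is $O(D)$ in $H^1_G(\{|y|>R_1\})$. By \eqref{point} and interior estimates, it is also $O(D)$ in $C^1_{loc}(\{|y|>R_1\})$.

Using a fixed cutoff function, we glue $w_j$ on $\{|y|\le R_1+1\}$ to $\tilde w$ on $\{|y|\ge R_1+2\}$, and call the result $w'$. Then $\cE(w')=\cE(w_j)+O(D^2)$, the bounds \eqref{slice} and \eqref{point} hold for $w'$, and $\cM(w')=0$ for $|y|>R_1+2$. Thus $\hat w:=w'\circ\Xi_b$ belongs to $X_0$ and satisfies
\begin{gather}
0\le\hat w\le CW,\qquad \|\cM_b(\hat w)\|_{Y_0}+|(\partial_b\cE_b)(\hat w)|\le CD,\label{hat}\\
\beta_{k+2}\le\cE_b(\hat w)-\cE(W)+CD^2.\label{goal}
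\end{gather}
Here we used $(\partial_b\cE_b)(\hat w)=\langle\cM(w'),\partial_b(\hat w\circ\Xi_b^{-1})\rangle$ and $\rho^{-m-1}\in L^2_{loc}$.

\medskip
\noindent\emph{Step 4. Comparison with the analytic family.}
Fix $\sigma\in(d/3,d/2)$ with $2\sigma(1+\theta_0)>d$, where $\theta_0$ is given by Lemma~\ref{Lfin}. Put
\[
\lambda:=\max\{\e_1,\dots,\e_J,D^{1/(2\sigma)}\},\qquad \xi:=(\ell(\hat w-W),b),\qquad \zeta:=\hat w-W_\xi.
\]
Then $\lambda\to0$, $\xi\to0$, $\ell\zeta=0$, $|\zeta|\le CW$ and
\begin{equation}\label{eqz}
\cA_\xi\zeta+g_\xi=\cM_b(\hat w)+\kappa_bF,\qquad F:=\hat w^p-W_\xi^p-pW_\xi^{p-1}\zeta.
\end{equation}
Since $|F|\le CW^{p-2}\zeta^2$, \eqref{Wbd} gives
\begin{equation}\label{F}
\|F\|_{Y_\nu}\le C\sup\rho^{-\nu}\jy^{-1}|\zeta/W|^2.
\end{equation}

Let $\gamma>0$. By \eqref{cores} and (R), there is $M$ such that, for large $j$, we have $\jy^{-1}|\zeta/W|\le\gamma$ outside the balls $B_{M\e_i}(y_i)$. Inside these balls $\zeta/W$ is bounded. Hence
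\[
\|F\|_{Y_{-\sigma}}\le C\gamma\|\zeta\|_{X_{-\sigma}}+C(M\lambda)^\sigma.
\]
Apply the first isomorphism of Lemma~\ref{Llin}, with $\nu=-\sigma$, to \eqref{eqz}. Choosing $\gamma$ small, we obtain
\begin{equation}\label{first}
\|\zeta\|_{X_{-\sigma}}+|g_\xi|\le C\lambda^\sigma.
\end{equation}

By \eqref{F}, this implies $\|F\|_{Y_{-2\sigma}}\le C\lambda^{2\sigma}$. Put $\eta:=\ell'\zeta$ and $Z:=Z(\xi,\eta)$. The left-hand side of \eqref{eqz} equals $\cA_\xi(\zeta-Z)+\Gamma_1$, and both $\ell$ and $\ell'$ vanish on $\zeta-Z$. The second isomorphism, with $\nu=-2\sigma$, yields
\begin{equation}\label{second}
\|\zeta-Z\|_{X_{-2\sigma}}+|\Gamma_1|+|\eta|^2\le C\lambda^{2\sigma}.
\end{equation}

The functional $\partial_b\cE_b$ is an integral over $\bigcup_iB_{2\delta}(y_i)$. Expanding its integrand, and using \eqref{first} and $\sigma<d/2$, we get
\begin{multline*}
\left|(\partial_b\cE_b)(\hat w)-(\partial_b\cE_b)(W_\xi)-\langle(\partial_b\cM_b)(W_\xi),\zeta\rangle\right|\\
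\le C\sum_i\int_{B_{2\delta}(y_i)}\left(|\nabla\zeta|^2+\rho^{-2}\zeta^2\right)\di y\le C\lambda^{2\sigma}.
\end{multline*}
With \eqref{hat} and \eqref{second}, this gives $|\Gamma_2|\le C\lambda^{2\sigma}$. By Lemma~\ref{Lfin},
\begin{equation}\label{H}
|H(\xi,\eta)|\le C\lambda^{2\sigma(1+\theta_0)}=o(\lambda^d).
\end{equation}

\medskip
\noindent\emph{Step 5. The energy.}
The trapezoidal rule is exact for the quadratic part of $\cE_b$. Hence
\[
\cE_b(\hat w)-\cE_b(W_\xi)=\tfrac12\langle\cM_b(\hat w)+g_\xi,\zeta\rangle+\int_{\RN}\cC(\hat w,W_\xi)\kappa_bG\di y.
\]
By \eqref{hat}, \eqref{first} and \eqref{second}, both $\langle\cM_b(\hat w),\zeta\rangle$ and $\langle g_\xi,\zeta-Z\rangle$ are $O(\lambda^{3\sigma})=o(\lambda^d)$. Together with \eqref{H}, this shows that
\[
\cE_b(\hat w)-\cE(W)=\int_{\RN}\cC(\hat w,W_\xi)\kappa_bG\di y+o(\lambda^d).
\]

By \eqref{first}, $|\cC(\hat w,W_\xi)|\le CW^{p+1}\min\{1,(\lambda/\rho)^{3\sigma}\}$. The integral outside the balls $B_\delta(y_i)$ is therefore $o(\lambda^d)$. In $B_\delta(y_i)$ we substitute $y=y_i+\lambda x$ and divide by $\lambda^d$. The new integrand is dominated by $C|x|^{d-N}\min\{1,|x|^{-3\sigma}\}$, which is integrable. Let $\alpha_i:=\lim\e_i/\lambda\in[0,1]$. By \eqref{cores}, the integrand converges to $G(y_i)\,\cC(U_{\alpha_i},u^*)$ for $x\ne0$. Lemma~\ref{Lcore} now gives
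\[
\cE_b(\hat w)-\cE(W)=\lambda^d\Big(-c_*\sum_iG(y_i)\alpha_i^d+o(1)\Big).
\]
If some $\alpha_i$ is positive, then this quantity is negative for large $j$. Otherwise $\lambda^d=D^{d/(2\sigma)}$ for large $j$. In both cases \eqref{goal} yields $\beta_{k+2}\le CD^{d/(2\sigma)}$. Since $d/(2\sigma)>1$, the proof is finished.
\end{proof}

\begin{proposition}\label{Pback}
All tangent flows of $u$ have the same profile $W$ and the same trace $h=v(\cdot,0)$. Moreover, $u(x,0)=h(x)+o(|x|^{-m})$ as $x\to0$.
\end{proposition}
\begin{proof}
By Proposition~\ref{Ploj}, $\beta_{k-2}=\beta_{k+2}+D_k^2\le2D_k^{1+\theta}$ for large $k$. With $\gamma:=\theta/(1+\theta)$, concavity gives
\[
\beta_{k-2}^\gamma-\beta_{k+2}^\gamma\ge\gamma\beta_{k-2}^{-1/(1+\theta)}D_k^2\ge cD_k.
\]
Hence $\sum_kD_k<\infty$. Let $w^\infty$ denote $u$ in the similarity variables. Letting $n\to\infty$ in \eqref{Dk}, we get $\int^\infty\|\Psi w^\infty_s\|\di s<\infty$. Thus $w^\infty(s)$ converges in $L^2_{loc}$ as $s\to\infty$, and all tangent flows agree for $t<0$. By Lemma~\ref{Lprof}(i) they are continuous near $(x,0)$ for $x\ne0$, so they agree at these points. The last assertion follows from (R).
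\end{proof}

\section{Uniqueness of the limit (forward)}
By Lemma~\ref{Lprof}(i) and \eqref{ss}, $h$ is positive, smooth for $x\ne0$ and homogeneous of degree $-m$. Let $v$ be any tangent flow of $u$. Comparison with linear Dirichlet problems in large balls shows that $v$ is a supersolution of problem~\eqref{P} on $(0,\infty)$ with $u_0=h$. Hence the minimal solution $V$ with $u_0=h$ is global, and
\begin{equation}\label{Vv}
V\le v\quad\text{for}\ t>0.
\end{equation}
By minimality, $V$ is invariant under scaling. Thus $V(x,t)=t^{-m/2}\varphi(x/\sqrt t)$, and $\varphi\in L^{p+1}_{loc}$ by \eqref{Vv}.

\begin{lemma}\label{Lphi}
The profile $\varphi$ is smooth, $C^{-1}\le\jy^m\varphi\le C$, and
\[
\cL_0\varphi+\varphi^p=0,\qquad\text{where}\quad \cL_0:=\Delta+\frac y2\cdot\nabla+\frac m2.
\]
\end{lemma}
\begin{proof}
For $\mu>1$, let $\varphi_\mu$ be the profile of the minimal solution with initial data $\mu^{-1/(p-1)}h$. It is bounded, by Lemma~\ref{Ltrunc} with $\e=0$, and it increases to $\varphi$ as $\mu\downarrow1$. For $1<\mu'<\mu$, convexity shows that $\varphi_{\mu'}-\varphi_\mu$ is a positive supersolution of the equation linearized at $\varphi_\mu$. Therefore
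\[
p\int\varphi_\mu^{p-1}f^2e^{|y|^2/4}\di y\le\int|\nabla f|^2e^{|y|^2/4}\di y\quad\text{for}\ f\in C_c^1(\RN).
\]
We argue as in Crandall--Rabinowitz~\cite{CR75}. Given a cutoff function $\chi_0$, take $f=\varphi_\mu^{(p+1)/2}\chi_0$, and test the equation with $\varphi_\mu^p\chi_0^2e^{|y|^2/4}$. This gives
\[
\left(p-\frac{(p+1)^2}{4p}\right)\int\varphi_\mu^{2p}\chi_0^2e^{|y|^2/4}\di y\le C\int_{\operatorname{supp}\chi_0}\varphi^{p+1}\di y.
\]
The coefficient on the left is positive. Hence $\varphi_\mu^{p-1}$ is bounded in $L^{m+2}_{loc}$. Since $m+2>N/2$, elliptic estimates bound $\varphi_\mu$ locally uniformly, and $\varphi$ is a smooth solution. The lower bound follows from $\varphi\ge S(1)h$. The upper bound follows from \eqref{Vv}, because $v$ is bounded near $\{|x|=1,\ t=0\}$.
\end{proof}

\begin{proposition}\label{Pfor}
Every tangent flow $v$ of $u$ equals $V$ for $t>0$.
\end{proposition}
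\begin{proof}
Let $\cL:=\cL_0+p\varphi^{p-1}$. Conjugation by $e^{|y|^2/8}$ transforms $\cL$ into $\Delta-|y|^2/16$ plus a bounded potential. Thus $\cL$ is self-adjoint with compact resolvent in $L^2(e^{|y|^2/4}\di y)$. Its largest eigenvalue $\Lambda$ is simple, with an eigenfunction $\Phi$ such that $0<\Phi\le Ce^{-|y|^2/8}$.

\medskip
\noindent\emph{Case 1: $\Lambda\ge0$.}
The function $\zeta(y,s):=e^{ms/2}(v-V)(e^{s/2}y,e^s)\ge0$ solves
\[
\zeta_s=\cL\zeta+F,\qquad F:=(\varphi+\zeta)^p-\varphi^p-p\varphi^{p-1}\zeta\ge0.
\]
Let $f_0,f_1\ge0$ be bounded with compact support, and suppose that $f_0\le\zeta(s_1)$ and $f_1\le F(s)$ for $s\ge s_1$. Comparison in large balls gives
\[
\zeta(s)\ge e^{(s-s_1)\cL}f_0+\int_0^{s-s_1}e^{\tau\cL}f_1\di\tau.
\]
If $f_i\not\equiv0$, then $e^{-\Lambda\tau}e^{\tau\cL}f_i$ converges locally uniformly to a positive multiple of $\Phi$. In particular, $e^{\tau\cL}f_i\ge c>0$ in $B_1$ for all $\tau\ge1$.

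Suppose that $\zeta\not\equiv0$. Taking $f_1=0$, we find that $\zeta\ge c$ in $B_1$ for large $s$, and hence $F\ge c'>0$ there. Taking next $f_0=0$ and $f_1=c'\mathbf 1_{B_1}$, we find that $\zeta\ge c''s$ in $B_1$ for large $s$. But \eqref{morrey} implies $\int_s^{s+1}\int_{B_1}\zeta^{p+1}\le C$ for all $s$. This contradiction shows that $v=V$.

\medskip
\noindent\emph{Case 2: $\Lambda<0$.}
By Lemma~\ref{Lphi},
\[
\cL\left(\jy^{-m}+\jy^{-m-1}\right)=-\tfrac12\jy^{-m-1}+O(\jy^{-m-2}).
\]
For large $M$, the function $\omega:=\jy^{-m}+\jy^{-m-1}+M\Phi$ therefore satisfies $\cL\omega\le-c\jy^{-m-1}$ and $\omega\le C\varphi$ in $\RN$. For small $\e>0$,
\[
\cL_0(\varphi+\e\omega)+(\varphi+\e\omega)^p\le\e\cL\omega+C\e^2\varphi^p\le0.
\]
Thus $\bar u:=t^{-m/2}(\varphi+\e\omega)(x/\sqrt t)$ is a classical supersolution for $t>0$, and
\[
\bar u\ge S(t)h+\e(|x|^2+t)^{-m/2}.
\]

By Proposition~\ref{Pback}, there is $r\in(0,R)$ such that $u(x,0)\le h(x)+\frac\e2|x|^{-m}$ for $0<|x|\le r$. By \eqref{outer}, $u$ is continuous near $\partial B_r\times\{0\}$. Hence $u\le\bar u$ on $\partial B_r\times(0,\tau)$ for some $\tau>0$. Each $u_n$ is continuous on $\overline{B_r}\times[0,\tau]$, so $u_n<\bar u$ in $\overline{B_r}$ for small $t>0$. The comparison principle gives $u_n\le\bar u$ in $B_r\times(0,\tau)$. Letting $n\to\infty$, we get $u\le\bar u$ there. Since $\bar u$ is invariant under scaling, $v\le\bar u$ for $t>0$. Letting $\e\to0^+$ and using \eqref{Vv}, we conclude that $v=V$.
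\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{T1}}]
We may assume that $z_0=0$. By Propositions~\ref{Pback} and~\ref{Pfor}, $u$ has exactly one tangent flow $v$. Lemmas~\ref{Lprof} and~\ref{Lphi} give (i) and (ii). They also show that $v$ is bounded near every point of $\{t\ge0\}\setminus\{0\}$. The asserted convergence follows from (R). Since $v$ is continuous and positive on the compact set $\{|x|^2+t=1,\ t\ge0\}$, we obtain \eqref{main}.

For $k\ge1$, let $\Sigma_k$ be the set of those $z_0=(x_0,t_0)\in\Sigma(u)$ for which
\[
\Sigma(u)\cap Q_{1/k}(z_0)\cap\{t\ge t_0\}=\{z_0\}.
\]
By \eqref{main}, $\Sigma(u)=\bigcup_k\Sigma_k$. Distinct points of $\Sigma_k$ are at parabolic distance at least $1/k$. Hence $\Sigma(u)$ is at most countable.
\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{T2}}]
By Proposition~\ref{Pmin}, Theorem~\ref{T1} applies. Let $\operatorname{supp}u_0\subset B_{R_0}$, and choose $x'\in B_1$ with $(x',t_0)\notin\Sigma(u)$. If $|x|\ge2R_0+1$, then every point of $B_{R_0}$ is closer to $x'$ than to $x$. Comparing $u_n$ with its reflection in the hyperplane bisecting $x$ and $x'$, we obtain $u(x,t)\le u(x',t)$. Thus $u$ is bounded for $|x|\ge2R_0+1$ and $t$ near $t_0$.

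The set $\Sigma(u)\cap\{t=t_0\}$ is therefore compact. It is discrete by \eqref{main}, and hence finite. Outside any neighborhood of it, $u$ is bounded for $t$ near $t_0$. Together with \eqref{main}, this gives $\|u(t)\|_{L^\infty}\le C(t-t_0)^{-1/(p-1)}$ on an interval $(t_0,t_0+\tau)$. Finally, let $\varphi_1,\dots,\varphi_l$ be the forward profiles at the points of this set. By Theorem~\ref{T1}(iii),
\[
\lim_{t\to t_0^+}(t-t_0)^{\frac1{p-1}}\|u(t)\|_{L^\infty(\RN)}=\max_{1\le i\le l}\|\varphi_i\|_{L^\infty(\RN)}.\qedhere
\]
\end{proof}

\end{document}
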